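\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\begin{center}
{\Large\bf THE OPENNESS OF K-SEMISTABILITY\\[4pt] FOR NON-RULED SURFACES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
K-semistability is shown to be a Zariski open condition in families of smooth projective surfaces of non-negative Kodaira dimension, with arbitrary polarization. More generally, Donaldson's measure of instability is upper semicontinuous and takes finitely many values in such a family. The main step is an explicit bound for the degree of the curves needed to destabilize a surface, obtained from the Hodge index theorem on a resolution.
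\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective variety and $L\to X$ an ample line bundle. The pair $(X,L)$ is K-semistable \cite{T,D02} if none of its test configurations has negative Donaldson-Futaki invariant. The K-moduli conjecture, as formulated by Odaka \cite{O}, predicts that K-semistable polarized varieties have a good moduli theory. Its first requirement is that K-semistability be Zariski open in families. The difficulty is that test configurations have unbounded complexity. A priori, each of countably many proper subvarieties of the base could be destabilized for a different reason.

For Fano varieties with $L=-K_X$, openness is a theorem of Blum-Liu-Xu \cite{BLX} and Xu \cite{Xu}. The argument has three steps:

\medskip
1) Instability can be detected using divisors which lie in a bounded family.

2) The resulting invariants are constant along finitely many strata.

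3) Instability passes from general fibers to special fibers.
\medskip

In the Fano case, the first step rests on Birkar's boundedness of complements, and the second on the invariance of log plurigenera. The third is due to Blum-Liu \cite{BL}.

For a general polarization there is no theory of complements, and much less is known. Smooth varieties with $K_X\equiv0$ or $L=K_X$ are always K-semistable \cite{O12}. Hashizume-Hattori \cite{HH} proved openness of uniform adiabatic K-stability for Calabi-Yau fibrations over curves. Dervan \cite{De} showed that, when automorphism groups are finite, the existence of a constant scalar curvature K\"ahler metric is a very general property. To our knowledge, the Zariski openness of K-semistability has remained open even for surfaces with ample canonical bundle. Such surfaces can have unstable polarizations, as Ross \cite{R} discovered.

In this note we carry out the three steps for all smooth surfaces of non-negative Kodaira dimension and all polarizations. We represent a test configuration by a piecewise linear path of nef divisors on a resolution, and stop the path when it is most destabilizing. At that moment the Hodge index theorem bounds the degree of the curves involved. The number of blown-up points remains unbounded, but points can always be deformed. Step 3) uses an extension theorem of Ohsawa-Takegoshi type. The hypothesis on the Kodaira dimension enters only in step 1). We do not settle the case of ruled surfaces.

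Several of our tools have antecedents. Ross-Thomas \cite{RT} computed Futaki invariants by slicing flag ideals, and Panov-Ross \cite{PR} studied the curves which destabilize a surface in the sense of slope. Our paths are algebraic instances of the test curves of Ross-Witt Nystr\"om \cite{RW}, for which Xia \cite{Xi} has given integral formulas close to (\ref{M}) below. Taking flat limits of filtrations follows \cite{BL}. Shifting vanishing orders by a small multiple of the log discrepancy is related to the approximations of the entropy by Boucksom-Jonsson \cite{BJ} and Darvas-Zhang \cite{DZ}.

\section{Statement of theorem}

Let $(X,L)$ be a smooth polarized surface over $\C$. We write line bundles additively, and put
$$K=K_X,\qquad V=L^2,\qquad \mu=\frac{K\cdot L}{L^2}.$$
Let $(\cT,\cL)$ be a normal semiample test configuration, compactified over $\PP^1$. Its non-Archimedean Mabuchi invariant is
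\begin{equation}\label{MNA}
M(\cT,\cL)=\frac1V\Big(K^{\log}_{\cT}\cdot\cL^2-\frac{2\mu}{3}\cL^3\Big),
\qquad K^{\log}_{\cT}=K_{\cT/\PP^1}+\cT_{0,{\rm red}}-\cT_0 .
\end{equation}
Its norm $\|(\cT,\cL)\|$ is the standard deviation of its Duistermaat-Heckman measure, that is, of the limiting distribution of its normalized weights. Both are unchanged by pull-back, and by adding a multiple of $\cT_0$ to $\cL$. The invariant $M$ is at most the Donaldson-Futaki invariant, with equality after a suitable normalized base change. Thus $(X,L)$ is K-semistable if and only if $M\ge0$ for all $(\cT,\cL)$. For these facts see \cite[Sections 6--8]{BHJ}. Set
$$\fD(X,L)=\sup\Big\{\frac{-M(\cT,\cL)}{\|(\cT,\cL)\|}\ :\ M(\cT,\cL)<0\Big\},$$
with $\fD(X,L)=0$ if $(X,L)$ is K-semistable. Up to normalization, this is Donaldson's lower bound for the Calabi functional \cite{D05}.

We recall how test configurations arise from flag ideals (\cite{O13}, \cite[Section 2.6]{BHJ}). Let $f_\alpha\in H^0(X,rL)$ be finitely many non-zero sections without common zeros. Give them weights $\sigma_\alpha\in r^{-1}{\bf Z}_{\ge0}$, and let $T=\max\sigma_\alpha$. Let $w$ be the coordinate on $\PP^1$, and let
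\begin{equation}\label{flag}
\mathfrak b=\big(f_\alpha\,w^{r(T-\sigma_\alpha)}\big)_\alpha\subset\cO_{X\times\PP^1},
\end{equation}
an ideal which is trivial outside $X\times\{0\}$. Let $\cT$ be its normalized blow-up, write $\mathfrak b\cO_\cT=\cO(-r\cE)$, and put $\cL=L-\cE+T\cT_0$. Then $(\cT,\cL)$ is a semiample test configuration. Up to pull-back and addition of a multiple of the central fiber, all of them arise in this way.

\begin{theorem}\label{main}
Let $\cX\to S$ be a smooth projective morphism to a complex algebraic variety, whose fibers $X_t$ are connected surfaces of non-negative Kodaira dimension. Let $L$ be a relatively ample line bundle on $\cX$.

\smallskip
{\rm(a)} The set of $t\in S$ for which $(X_t,L_t)$ is K-semistable is Zariski open.

\smallskip
{\rm(b)} The function $t\mapsto\fD(X_t,L_t)$ takes finitely many values and is upper semicontinuous in the Zariski topology.

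\smallskip
{\rm(c)} For each fiber $X$, the supremum defining $\fD(X,L)$ can be restricted to flag ideals whose zero set consists of finitely many points and a reduced, possibly empty, curve $C\subset X$ with
\begin{equation}\label{d0}
L\cdot C\le d_0:=12L^2+4(K\cdot L)\,(1+3K\cdot L+12L^2).
\end{equation}
\end{theorem}

Smooth polarized surfaces with a fixed Hilbert polynomial form a bounded family \cite{MM}. So by (a), those which are K-semistable and of non-negative Kodaira dimension form an algebraic stack of finite type.

\section{Proof of theorem}

We first translate test configurations into divisors on surfaces. The three steps of the introduction are then Lemmas \ref{bounded}, \ref{spread} and \ref{special}.

\subsection{Profiles}

A {\it model} of $X$ is a birational morphism $\pi:Y\to X$ from a smooth projective surface. We denote the pull-backs of $K$ and $L$ by the same letters. For a prime divisor $E\subset Y$, let $A(E)=1+\ord_E(K_{Y/X})$ be its log discrepancy.

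A {\it profile} for $(X,L)$ is a family of $\R$-divisors on a model $Y$,
$$N_s=\sum_E a_E(s)E,\qquad 0\le s\le T,$$
where the sum is finite, each $a_E$ is non-negative, convex and piecewise linear with $a_E(0)=0$, and
$$P_s=L-N_s\quad\hbox{is nef for all }s.$$
The $a_E$ are non-decreasing. Convexity gives $N_s\le(s/T)N_T$, so
\begin{equation}\label{big}
P_s-(1-s/T)L\quad\hbox{is pseudoeffective.}
\end{equation}
Let $B_s$ be the reduced divisor consisting of the components of $N_s$ and all $\pi$-exceptional curves. Then
\begin{equation}\label{KB}
K_Y+B_s=K+\sum_{E\subset B_s}A(E)E .
\end{equation}
If $E$ is exceptional and is not a component of $N_s$, then $0\le E\cdot P_s=-E\cdot N_s\le0$, so $E\cdot P_s=0$. Define
\begin{equation}\label{M}
b(s)=(K_Y+B_s)\cdot P_s-\mu P_s^2,\qquad M(N)=\frac2V\int_0^Tb(s)\,ds .
\end{equation}
Let $\|N\|$ be the standard deviation of the probability measure on $[0,T]$ which gives mass $P_s^2/V$ to $[s,T]$. It is positive unless $N=0$. By the projection formula, $b(s)$ and $P_s^2$ do not change when $N$ is pulled back to a higher model.

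Let $0=s_0<\dots<s_q=T$ be a subdivision on which $N_s$ is linear. We call the profile {\it rational} if the $s_i$ and the $N_{s_i}$ are rational and $B_T$ has simple normal crossings. We call it {\it good} if moreover $P_{s_i}$ is ample for $i\ge1$.

\begin{lemma}\label{profile}
{\rm(i)} Let $N$ be a profile on a model where $B_T$ has simple normal crossings. There are good profiles on the same model, with the same divisor $B_T$, whose invariants $M$ and $\|\cdot\|$ are arbitrarily close to those of $N$.

{\rm(ii)} Every flag ideal determines a rational profile with the same invariants $M$ and $\|\cdot\|$. Every good profile arises in this way from a flag ideal with zero set $\pi({\rm Supp}\,N_T)$.
\end{lemma}

In particular, $\fD(X,L)$ can be computed with profiles.

\medskip
{\it Proof of Lemma \ref{profile}.} (i) Choose an effective exceptional $\Q$-divisor $G$ such that $L-G$ is ample on $Y$ (see e.g.\ \cite[Lemma 2]{PS}). Replace $N_s$ by $(1-\eta)N_s+\eta(s/T)G$, with $\eta>0$ small. This makes $P_s$ ample for $s>0$ and does not change $B_s$. Now write $N_s=\sum_{i<q}(s-s_i)_+N^{(i)}$ with $N^{(i)}$ effective. Approximate the $s_i$, $i\geq1$, and the $N^{(i)}$ by rational ones, keeping the supports fixed. The invariants vary continuously under both operations.

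\smallskip
(ii) Given the ideal (\ref{flag}) and a divisorial valuation $v$ on $X$, set
\begin{equation}\label{nv}
n_v(s)=\min\Big\{\frac1r\sum\theta_\alpha v(f_\alpha)\ :\ \theta_\alpha\ge0,\ \sum\theta_\alpha=1,\ \sum\theta_\alpha\sigma_\alpha\ge s\Big\}.
\end{equation}
This function is convex, vanishes at $0$, and has breakpoints only among the $\sigma_\alpha$. For rational $s$, the polytope of admissible $\theta$ has rational vertices. Hence $n_v(s)=v(\mathfrak c_s)/p$ for a suitable $p$, where $\mathfrak c_s$ is generated by the sections
\begin{equation}\label{monomials}
\prod_\alpha f_\alpha^{\,p\theta_\alpha/r}\in H^0(X,pL),\qquad\theta\ \hbox{a vertex.}
\end{equation}
Let $Y$ be a log resolution of the ideals $\mathfrak c_{\sigma_\alpha}$, and put $a_E=n_{\ord_E}$. Then $v(N_s)=n_v(s)$ for all $v$ and $s$. The $P_{\sigma_\alpha}$ are semiample, so $N$ is a rational profile.

Conversely, let $N$ be good. Take $r$ so that the $rs_i$ are integers and the $rP_{s_i}$ are integral and base point free. Let the $f_\alpha$ run through bases of the spaces $H^0(Y,rP_{s_i})\subset H^0(X,rL)$, with weights $s_i$. By convexity, (\ref{nv}) returns $N$.

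It remains to compare the invariants. For $p$ sufficiently divisible, consider on $Y\times\PP^1$ the ideal
$$\mathfrak a=\sum_i\cO(-pN_{s_i})\,w^{p(T-s_i)} .$$
By (\ref{nv}), it has the same integral closure as the pull-back of $\mathfrak b^{p/r}$. So its normalized blow-up $\cW$ maps birationally to $\cT$, and by the projection formula we may compute (\ref{MNA}) on $\cW$.

The ideal $\mathfrak a$ is monomial with respect to the normal crossing divisor $B_T\times\PP^1+Y\times\{0\}$. Integral closures of its powers are therefore given by Newton polyhedra. By convexity of the $a_E$, for $k$ divisible, $f\,w^{k(T-s)}$ lies in the integral closure of $\mathfrak a^{k/p}$ if and only if ${\rm div}f\ge kN_s$. Thus the sections of $kL$ of weight at least $ks$ form a space of dimension $k^2P_s^2/2+o(k^2)$, and the two norms agree.

Next let $\Lambda$ be a $\Q$-divisor on $Y$ such that all $\Lambda-N_{s_i}$ are ample. Then $\Lambda-\cE+T\cW_0$ is semiample. Counting its sections according to the power of $w$ gives
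\begin{equation}\label{cube}
(\Lambda-\cE+T\cW_0)^3=3\int_0^T(\Lambda-N_s)^2ds .
\end{equation}
Both sides are polynomials in $\Lambda$, so this holds for every $\Lambda$. Evaluating and differentiating at $\Lambda=L$, we obtain, for any divisor $\Gamma$ on $Y$,
\begin{equation}\label{two}
\cL^3=3\int_0^TP_s^2\,ds,\qquad \Gamma\cdot\cL^2=2\int_0^T\Gamma\cdot P_s\,ds .
\end{equation}
For $E\subset B_T$, let $\tilde E\subset\cW$ be the strict transform of $E\times\PP^1$, and let $s_E=\max\{s:a_E(s)=0\}$. Only the terms of $\mathfrak a$ with $s_i\le s_E$ survive on $E\times\PP^1$. The argument for (\ref{cube}), with the curve $E$ in place of $Y$, gives
\begin{equation}\label{Etilde}
\tilde E\cdot\cL^2=2\int_0^{s_E}E\cdot P_s\,ds .
\end{equation}
Finally, $\cW\to Y\times\PP^1$ is toroidal and its exceptional divisors lie over $w=0$. Hence
$$K^{\log}_\cW=(K_Y+B_T)-\sum_{E\subset B_T}\tilde E,$$
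where the first term is pulled back from $Y$. Substitute (\ref{two}) and (\ref{Etilde}) in (\ref{MNA}), and recall that $E\cdot P_s=0$ if $E$ is exceptional and $s\le s_E$. The result is (\ref{M}). Q.E.D.

\subsection{The degree of a destabilizing curve}

The next lemma is the key estimate. It holds on every smooth surface, and its constants do not depend on the model. We shall use Reider's theorem \cite{Re} that $K+3L$ is base point free and $K+4L$ is very ample.

\begin{lemma}\label{degree}
Let $P$ be a nef $\R$-divisor on a model $Y$, with $P^2>0$, and let $\ell=L\cdot P$. Let $C\subset X$ be a reduced curve, with strict transform $\tilde C\subset Y$. Then
$$(K_Y+\tilde C)\cdot P\ \ge\ \frac{P^2}{4\ell}\,(L\cdot C)-3\ell .$$
\end{lemma}

{\it Proof of Lemma \ref{degree}.} Factor $\pi$ into point blow-ups, and let $e_i$ be the total transforms of the exceptional curves, so that $e_i\cdot e_j=-\delta_{ij}$. Let $P_X=\pi_*P$, which is nef. Then
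$$P=P_X-\sum\nu_ie_i,\qquad\tilde C=C-\sum m_ie_i,\qquad K_Y=K+\sum e_i,$$
where $\nu_i\ge0$, the $m_i$ are non-negative integers, and $\sum\nu_i^2=P_X^2-P^2$. Thus
\begin{equation}\label{expand}
(K_Y+\tilde C)\cdot P=(K+C)\cdot P_X-\sum\nu_i(m_i-1).
\end{equation}

The curve $\tilde C$ is reduced and has at most $L\cdot C$ components. Hence $\tilde C\cdot(K_Y+\tilde C)=-2\chi(\cO_{\tilde C})\ge-2L\cdot C$. Put $H=K+3L$ and $Z=C+H/2$. Since $H$ is nef,
$$0\le\sum m_i(m_i-1)\le C^2+K\cdot C+2L\cdot C\le Z^2 .$$
Also $Z\cdot L\ge L\cdot C>0$, so $Z$ lies in the closed positive cone of the intersection form on $X$. The terms of the sum in (\ref{expand}) with $m_i=0$ are non-positive. For the others, $(m_i-1)^2\le m_i(m_i-1)$. The Cauchy-Schwarz inequality and the Hodge index theorem now give
$$\sum\nu_i(m_i-1)\le\sqrt{P_X^2-P^2}\,\sqrt{Z^2}\le\sqrt{1-\frac{P^2}{P_X^2}}\ Z\cdot P_X\le\Big(1-\frac{P^2}{2P_X^2}\Big)Z\cdot P_X .$$
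Since $K+C=Z+H/2-3L$, equation (\ref{expand}) yields
\begin{equation}\label{almost}
(K_Y+\tilde C)\cdot P\ge\frac{P^2}{2P_X^2}\,Z\cdot P_X-3\ell .
\end{equation}
The class $2\ell P_X-(P_X^2)L$ has square $(P_X^2)^2L^2>0$ and has positive intersection with $P_X$. It therefore lies in the positive cone, and its intersection with $Z$ is non-negative. So $Z\cdot P_X\ge P_X^2\,(L\cdot C)/(2\ell)$. Inserting this in (\ref{almost}) proves the lemma. Q.E.D.

\medskip
By the {\it curve of a profile} we mean the reduced curve $\pi_*B_T\subset X$.

\begin{lemma}\label{bounded}
Assume that $X$ has non-negative Kodaira dimension, and let $N$ be a profile with $M(N)<0$. There is $T'\in(0,T]$ such that the restriction $N'$ of $N$ to $[0,T']$ satisfies
$$M(N')\le M(N),\qquad\|N'\|\le\|N\|,$$
and the curve $C$ of $N'$ satisfies $L\cdot C\le d_0$.
\end{lemma}

{\it Proof of Lemma \ref{bounded}.} Let $T'$ be the first point of $[0,T]$ at which $s\mapsto\int_0^sb$ attains its minimum. Then $M(N')\le M(N)$. The probability measure of $N'$ is the image of that of $N$ under the $1$-Lipschitz map $s\mapsto\min(s,T')$, so $\|N'\|\le\|N\|$.

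By the choice of $T'$, there are $s<T'$ arbitrarily close to $T'$ with $b(s)<0$. Fix one for which $B_s=B_{T'}$. Write $P=P_s$ and $\ell=L\cdot P\le V$. Then $P^2>0$ by (\ref{big}), and
\begin{equation}\label{neg}
(K_Y+B_s)\cdot P<\mu P^2 .
\end{equation}

Let $h=(K+4L)\cdot L$. We claim that $a_E(s)\le hA(E)$ for all $E$. Since $P$ is big, it is numerically equivalent to an effective $\R$-divisor $D'$. Then $D'+N_s\equiv L$, so $D'+N_s$ is the pull-back of an effective divisor $D\equiv L$ on $X$. As $K+4L$ is very ample, $D$ has multiplicity at most $h$ at every point. Hence $(X,D/h)$ is log canonical \cite[Proposition 9.5.13]{L}, which proves the claim.

Since $K$ is pseudoeffective, $K\cdot P\ge0$ and $\mu\ge0$. By (\ref{KB}) and the claim,
$$(K_Y+B_s)\cdot P\ge\frac1h\,N_s\cdot P=\frac{\ell-P^2}{h}.$$
Together with (\ref{neg}), this gives $\ell\le(1+h\mu)P^2$. Now $\tilde C\le B_s$ and $P$ is nef. So Lemma \ref{degree} and (\ref{neg}) imply
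$$L\cdot C\le4\mu\ell+\frac{12\ell^2}{P^2}\le4\mu V+12V(1+h\mu)=d_0 .$$
Q.E.D.

\subsection{Deforming a profile}

We return to the family $\cX\to S$. Let $Z\to S$ be a morphism from an irreducible variety. A {\it family of log models} over $Z$ consists of a morphism $\cY\to\cX_Z$, obtained by successively blowing up sections, and a relative simple normal crossing divisor on $\cY$ containing the exceptional locus. We require the components of this divisor to have irreducible fibers over $Z$.

A {\it family of good profiles} is a family of log models, with a function $a_E(s)$ for each component $E$, which restricts to a good profile on every fiber. Intersection numbers are constant in such a family, and hence so are $M$ and $\|\cdot\|$.

\begin{lemma}\label{spread}
Assume that $S$ is irreducible, and fix $d$. There is a dense Zariski open set $U\subset S$ with the following property. Let $t\in U$, and let $N$ be a profile for $(X_t,L_t)$ whose curve has $L$-degree at most $d$. Then there are families of good profiles, over irreducible varieties dominating $S$, whose invariants $M$ and $\|\cdot\|$ are arbitrarily close to those of $N$.
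\end{lemma}

{\it Proof of Lemma \ref{spread}.} The reduced curves of degree at most $d$ in the fibers, including the empty curve, form a bounded family. Take embedded resolutions over the geometric generic points of the parameter space, spread them out, and apply Noetherian induction. We obtain finitely many smooth irreducible varieties $Z_i\to S$, carrying families of log models, such that each of our curves has a log resolution among their fibers. Let $U$ be the complement of the closures of the images of those $Z_i$ which do not dominate $S$.

Let $t\in U$, and let $N$ be a profile on a model $Y$, with curve $C$ of degree at most $d$. There is a point $z$ over $t$, in a $Z_i$ dominating $S$, whose fiber is a log resolution of $C$. Passing to a higher model, we may assume that $Y$ is obtained from this fiber by a sequence of point blow-ups.

We extend these blow-ups to the family one at a time. The point to be blown up lies on exactly two, one or none of the components of the normal crossing divisor. The corresponding locally closed stratum of the total space is smooth over the base. Take as new base the connected component of this stratum containing the point. It is smooth and irreducible, and it dominates the old base. Pull the family back, blow up the tautological section, and add the exceptional divisor to the normal crossing divisor. The result is again a family of log models.

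We arrive at a family of log models over a variety dominating $S$, which has $Y$ as a fiber, and in which every component of $B_T$ extends. Approximate $N$ by a good profile on $Y$, using Lemma \ref{profile}(i), and use its coefficients on all fibers. The finitely many $P_{s_i}$, $i\ge1$, remain ample over a Zariski open subset of the base. There we have a family of good profiles. Q.E.D.

\subsection{Passing to a special fiber}

We need a form of the $L^{2/m}$ extension theorem of Berndtsson-P\u aun \cite{BP}, and we recall their argument.

\begin{lemma}\label{ext}
Let $\cX$ be a smooth projective family over a neighborhood of the closed unit disc, and let $\cX'$ be its part over the open disc. Let $\cG\to\cX$ be a line bundle with a weight $\phi$ which is a decreasing limit of smooth plurisubharmonic weights. Suppose that $u\in H^0(X_0,mK_{X_0}+\cG)$ extends to $\cX$, and that
$$I=\int_{X_0}|u|^{2/m}e^{-\phi/m}<\infty .$$
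Then $u$ has an extension $\tilde u\in H^0(\cX',mK_{\cX}+\cG)$ with $\int_{\cX'}|\tilde u|^{2/m}e^{-\phi/m}<\infty$.
\end{lemma}

{\it Proof of Lemma \ref{ext}.} Assume that $u\neq0$ and, at first, that $\phi$ is smooth. Let $u_j$ be an extension with $I_j=\int_{\cX'}|u_j|^{2/m}e^{-\phi/m}<\infty$; one exists by hypothesis. The weight
$$\psi=\Big(1-\frac1m\Big)\log|u_j|^2+\frac\phi m$$
on $(m-1)K_\cX+\cG$ is plurisubharmonic, and $\int_{X_0}|u|^2e^{-\psi}=I$. The Ohsawa-Takegoshi theorem for projective families \cite[Theorem 3.1]{S} gives an extension $u_{j+1}$ with $\int_{\cX'}|u_{j+1}|^2e^{-\psi}\le C_0I$, where $C_0$ is an absolute constant. By H\"older's inequality, $I_{j+1}\le(C_0I)^{1/m}I_j^{1-1/m}$. Thus $I_j\le2C_0I$ for large $j$. This bound is uniform, so the general case follows from Montel's theorem and Fatou's lemma. Q.E.D.

\medskip
We shall also use two standard results on surfaces.

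\smallskip
(Z) On the big cone, the Zariski decomposition $Q=\langle Q\rangle+{\rm Neg}(Q)$ is locally piecewise linear. The volume $\vol(Q)=\langle Q\rangle^2$ is of class $C^1$, with differential $2\langle Q\rangle$ \cite{BKS}. The function $\vol^{1/2}$ is concave \cite[Theorem 11.4.9]{L}.

\smallskip
(F) Let $W_\bullet$ be a graded linear series such that $W_k$ defines a birational map for all large $k$, and $\dim W_k=vk^2/2+o(k^2)$. Let $M_k$ be the moving part of $W_k$ on a resolution of its base ideal. Then $\liminf M_k^2/k^2\ge v$. This follows from Fujita approximation for graded linear series \cite[Theorem 3.5]{LM}, since products of $j$ elements of $W_k$ give sections of $jM_k$.

\begin{lemma}\label{special}
Let $(\cX,L)\to\Delta$ be a smooth family of polarized surfaces over a smooth affine curve, and let $0\in\Delta$. Let $N$ be a family of good profiles over $\Delta\setminus\{0\}$ with $M(N)<0$. Then
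$$\fD(X_0,L_0)\ge-M(N)/\|N\| .$$
\end{lemma}

{\it Proof of Lemma \ref{special}.} Denote the models by $Y_t$, and fix one of them, $Y=Y_{t_1}$. Fix $T'<T$. Let $\epsilon>0$ be a rational number, so small that $L_\epsilon=L-\epsilon K$ is relatively ample on $\cX$ and the $P_{s_i}-\epsilon K$, $i\ge1$, are ample on $Y$. Set
$$v^-(s)=(P_s-\epsilon K)^2,\qquad v^+(s)=\vol\big(P_s-\epsilon K+\epsilon(K_Y+B_s)\big).$$
By (Z), as $\epsilon\to0$ we have, uniformly on $[0,T']$,
\begin{equation}\label{limit}
v^\pm(s)\to P_s^2,\qquad\frac{\sqrt{v^+}\,\big(\sqrt{v^+}-\sqrt{v^-}\big)}{\epsilon}\to(K_Y+B_s)\cdot P_s .
\end{equation}
We first construct a profile on $X_0$ whose volumes are large enough. We then modify it so as to control the first term of $b(s)$.

\smallskip
{\it The flat limit.} Let $k$ be large and divisible, and let $0\le j\le kT$ be an integer. For general $t$, the spaces $H^0(Y_t,kL_\epsilon-\lceil kN_{j/k}\rceil)$ form a subbundle of the direct image of $kL_\epsilon$. It extends uniquely to a subbundle over $\Delta$. Let $W_{k,j}\subset H^0(X_0,kL_\epsilon)$ be its fiber at $0$.

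For rational $s\in(0,T)$, the spaces $W_{k,ks}$, with $k$ divisible, form a graded linear series, and $\dim W_{k,ks}=v^-(s)k^2/2+o(k^2)$. Since $N_s\le(s/T)N_T$,
$$W_{k,ks}\supset H^0\big(X_0,k(1-s/T)L_\epsilon\big)\cdot W_{ks/T,\,ks}.$$
The last factor is non-zero for large $k$, so (F) applies.

Take bases of all the $W_{k,j}$, with weights $j/k$. The construction (\ref{nv}) gives a rational profile for $(X_0,L_\epsilon)$,
$$N^k_s=\sum a^k_E(s)E,\qquad P_s^k=L_\epsilon-N_s^k,$$
on a model $Y^k$ of $X_0$. Let $v_0(s)=(P_s^k)^2$. If $ks$ is an integer, the fixed part of $W_{k,ks}$ is at least $kN^k_s$. So, as $k\to\infty$ through factorials, (F) gives $\liminf v_0(s)\ge v^-(s)$ for rational $s$. Since $v_0$ is non-increasing and $v^-$ is continuous,
\begin{equation}\label{lower}
\underline v:=\min(v_0,v^-)\to v^-\quad\hbox{uniformly on }[0,T'].
\end{equation}

\smallskip
{\it The modified profile.} For $0\le\delta\le2\epsilon$ and $s\le T'$, define on $Y^k$
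$$Q_s(\delta)=L_\epsilon+\delta K-\sum_E\big(a^k_E(s)-\delta A(E)\big)_+E,\qquad v_1(s)=\vol Q_s(\epsilon).$$
Then $Q_s(0)=P_s^k$ and $Q_s(\delta)\ge P_s^k+\delta K$. By (\ref{big}) there is a constant $c$, independent of $k$, $s$ and small $\epsilon$, such that $cP_s^k+K$ is pseudoeffective. Assume that $c\epsilon<1/2$. Then $Q_s(\delta)$ is big, and
\begin{equation}\label{v1low}
\sqrt{v_1}\ge(1-c\epsilon)\sqrt{v_0}.
\end{equation}
Put $P'_s=\langle Q_s(\epsilon)\rangle$ and
$$N'_s=\sum_E\big(a^k_E(s)-\epsilon A(E)\big)_+E+{\rm Neg}\,Q_s(\epsilon),\qquad 0\le s\le T',$$
so that $P'_s=L-N'_s$. Among the divisors which dominate the first sum and whose difference with $L$ is anti-nef, $N'_s$ is the smallest. Hence its coefficients are convex in $s$. They are piecewise linear by (Z), and $N'_0=0$. Thus $N'$ is a profile for $(X_0,L_0)$. Let $B'_s$ be its reduced divisor.

The right derivative of $Q_s(\delta)$ at $\delta=\epsilon$ is $K+\sum A(E)E$, summed over the $E$ with $a_E^k(s)>\epsilon A(E)$. Every other component of $B'_s$ is orthogonal to $P'_s$. Indeed, it is either a component of the negative part, or an exceptional curve outside the support of $N'_s$. By (\ref{KB}) and (Z), the right derivative of $\delta\mapsto(\vol Q_s(\delta))^{1/2}$ at $\epsilon$ is $(K_{Y^k}+B'_s)\cdot P'_s/\sqrt{v_1}$. This function is concave, because the subtracted coefficients are convex in $\delta$. Therefore
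\begin{equation}\label{chord}
(K_{Y^k}+B'_s)\cdot P'_s\le\frac{\sqrt{v_1}\,(\sqrt{v_1}-\sqrt{v_0})}{\epsilon}.
\end{equation}

\smallskip
{\it Comparison with the general fiber.} We claim that for rational $s\in(0,T']$,
\begin{equation}\label{upper}
v_1(s)\le v^+(s).
\end{equation}
Extend the chosen bases of the $W_{k,j}$ to sections of the corresponding subbundles. The products (\ref{monomials}) which define $N^k_s$ then extend to sections $g_i\in H^0(\cX,pL_\epsilon)$. By convexity of $N$, these vanish along $pN_s$ on $Y_t$ for general $t$. Let
$$\phi_s=\frac1p\log\sum|g_i|^2 .$$
Restrict to a coordinate disc around $0$, and let $\chi$ be a smooth plurisubharmonic weight on $L_\epsilon$. Then $\phi_s$ is the decreasing limit of the smooth plurisubharmonic weights $p^{-1}\log(\sum|g_i|^2+\eta e^{p\chi})$ as $\eta\to0$.

Let $m$ be large and divisible, and put $n=m/\epsilon$, $\cG=nL_\epsilon$ and $\phi=n\phi_s$. Then $mK+\cG=nL$, and every section of $nL$ on $X_0$ extends to $\cX$. Let
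$$u\in H^0\big(Y^k,nQ_s(\epsilon)-B^k_T\big)\subset H^0(X_0,nL),$$
where $B^k_T$ is the normal crossing divisor of the profile $N^k$. For each of its components,
$$\frac{\ord_E(u)}m-\frac{a_E^k(s)}\epsilon+A(E)>0 .$$
Changing variables to $Y^k$, we see that $|u|^{2/m}e^{-\phi/m}$ is integrable on $X_0$. Let $\tilde u$ be the extension given by Lemma \ref{ext}. By Fubini's theorem, $|\tilde u|^{2/m}e^{-\phi/m}$ is integrable on almost every $X_t$. Integrability near a general point of a component $E\subset B_s$ of $Y_t$ forces
$$\ord_E(\tilde u|_{X_t})>n\big(a_E(s)-\epsilon A(E)\big).$$
By (\ref{KB}), $\tilde u|_{X_t}$ is thus a section of $n\big(P_s-\epsilon K+\epsilon(K_{Y_t}+B_s)\big)$. For general $t$, this bundle has at most as many sections on $Y_t$ as on $Y$. The extensions of a basis of the sections $u$ remain linearly independent on $X_t$ for small $t$. Comparing dimensions and letting $m\to\infty$ proves (\ref{upper}). By continuity, (\ref{upper}) holds for all $s\in[0,T']$ other than the $s_i$.

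\smallskip
{\it Conclusion.} The function $x\mapsto x(x-\sqrt{\underline v})$ is increasing for $x\ge\sqrt{\underline v}/2$. So (\ref{v1low}), (\ref{chord}) and (\ref{upper}) give, outside a finite set of $s$,
$$(1-c\epsilon)^2\,\underline v\le(P'_s)^2\le v^+,\qquad
(K_{Y^k}+B'_s)\cdot P'_s\le\frac{\sqrt{v^+}\,\big(\sqrt{v^+}-\sqrt{\underline v}\big)}\epsilon .$$
Let $k\to\infty$, then $\epsilon\to0$, and then $T'\to T$. By (\ref{lower}) and (\ref{limit}), we obtain a sequence of profiles $N'$ for $(X_0,L_0)$ with $\|N'\|\to\|N\|$ and $\limsup M(N')\le M(N)$. The lemma now follows from Lemma \ref{profile}. Q.E.D.

\bigskip
{\it Proof of theorem.} By Lemmas \ref{profile} and \ref{bounded}, the invariant $\fD$ of a fiber can be computed with good profiles whose curve has degree at most $d_0$. The corresponding flag ideals have zero set $\pi({\rm Supp}\,N_T)$. This proves (c).

Write $\fD(t)=\fD(X_t,L_t)$. For (b), we may assume that $S$ is irreducible and of positive dimension. Then $d_0$ does not depend on $t$. Let $U$ be the open set given by Lemma \ref{spread} for $d=d_0$. We claim that
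\begin{equation}\label{final}
\fD(t_0)\ge\fD(t)\qquad\hbox{for all }t_0\in S,\ t\in U .
\end{equation}
Suppose that $\fD(t)>\gamma\ge0$. By Lemmas \ref{profile}, \ref{bounded} and \ref{spread}, there is a family of good profiles $N$, over a variety $Z$ dominating $S$, with $-M(N)/\|N\|>\gamma$. Choose a curve in $S$ through $t_0$ which meets a dense open subset contained in the image of $Z$. After a base change we obtain a smooth affine curve $\Delta\to S$, sending a point $0$ to $t_0$, such that $\Delta\setminus\{0\}$ lifts to $Z$. Lemma \ref{special} gives $\fD(t_0)>\gamma$, and (\ref{final}) follows.

Thus $\fD$ is constant on $U$, and this constant is its minimum on $S$. Noetherian induction, applied to $S\setminus U$, shows that $\fD$ takes finitely many values and that each set $\{\fD\ge\gamma\}$ is Zariski closed. This is (b). The K-unstable locus $\{\fD>0\}$ is a finite union of such sets, which proves (a). Q.E.D.

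\end{document}
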